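\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\B{\mathbb{B}}\def\rth{\mathbb{R}^3}
\def\S{\Sigma}\def\G{\Gamma}\def\ve{\varepsilon}\def\cP{\mathcal{P}}
\newcommand{\conv}{\operatorname{conv}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\ben}{\begin{enumerate}[1.]}\newcommand{\een}{\end{enumerate}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The uniqueness of the helicoid for anisotropic minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the properly embedded, simply connected surfaces in $\rth$ that are stationary for an even elliptic integrand $F$ with ellipticity ratio less than $8$, or more generally for an integrand that satisfies a Bernstein theorem for stable surfaces. Such a surface is a plane or a periodic $F$-helicoid. Up to translation and scaling, there is exactly one $F$-helicoid for each limit tangent plane. For the area integrand this is the theorem of Meeks and Rosenberg. Our proof is new in that case too: it uses neither the lamination theorem nor the one-sided curvature estimate of Colding and Minicozzi.
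\end{abstract}

\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 49Q05, 53C42

\noindent{\it Key words and phrases:} Anisotropic minimal surface, elliptic integrand, helicoid, multi-valued graph, limit leaf, stability, flux.

\section{Introduction}

In this paper we extend the uniqueness of the helicoid from the area functional to anisotropic surface energies. Meeks and Rosenberg~\cite{mr} proved that the plane and the helicoid are the only properly embedded, simply connected minimal surfaces in $\rth$. Their proof, and the later one by Bernstein and Breiner~\cite{bb}, rest on the theory of Colding and Minicozzi~\cite{cm}. The theorem identifies what an embedded disk looks like where its curvature is large, and in this role it underlies the limit lamination theorems of Meeks and Tinaglia~\cite{mt} for constant mean curvature surfaces. All of this work uses tools that are special to area, such as the monotonicity formula and the Weierstrass representation. As far as we know, no such classification was available for any integrand other than area and its linear images.

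\begin{definition}
An {\em integrand} is a smooth, positive, even function $F$ on $\rth-\{0\}$, homogeneous of degree one, such that $D^2F(\nu)$ is positive definite on $\nu^\perp$ for every unit vector $\nu$. Its {\em ellipticity ratio} is the largest eigenvalue of these forms divided by the smallest, as $\nu$ varies. A surface with unit normal $N$ is {\em $F$-minimal} if it is stationary for $\int F(N)$. We write $\cP$ for the class of properly embedded, simply connected $F$-minimal surfaces in $\rth$.
\end{definition}

\begin{definition}
A surface is {\em complete outside $y$} if each divergent path of finite length in it converges to the point $y\in\rth$. The integrand $F$ has {\em property} (S) if every two-sided stable $F$-minimal surface immersed in $\rth-\{y\}$ and complete outside $y$ is flat.
\end{definition}

For area, (S) is the Stability Lemma of~\cite{mpr}. De Rosa, Halavati and Wang~\cite{dhw} proved it for ellipticity ratio less than $8$; the short argument is recalled in the Appendix. {\em From now on, except in the Appendix, $F$ has property} (S). We do not know whether this hypothesis can be removed.

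An {\em $F$-helicoid with limit normal $\nu$} is a surface in $\cP$ that is invariant under a non-zero translation and whose Gauss map is a covering of $\mathbb S^2-\{\pm\nu\}$. Our main result is the following.

\begin{theorem}\label{main}
\ben
\item Every surface in $\cP$ is a plane or an $F$-helicoid.
\item For each unit vector $\nu$ there is exactly one $F$-helicoid with limit normal $\nu$, up to the maps $x\mapsto\lambda x+b$ with $\lambda\in\R-\{0\}$. It is invariant under a translation parallel to $DF(\nu)$.
\een
\end{theorem}

If $F$ is rotationally symmetric about $\nu$, this surface is the usual helicoid, which Kuhns and Palmer~\cite{kp} showed to be $F$-minimal. Together with Lemma~\ref{blowup} below, the theorem gives the local picture of embedded disks.

\begin{corollary}
Let $D_n$ be compact embedded $F$-minimal disks with points $x_n$ such that $|A|(x_n)\,d_{D_n}(x_n,\partial D_n)\to\infty$. Then there are $y_n\in D_n$ such that a subsequence of $|A|(y_n)(D_n-y_n)$ converges smoothly, on intrinsic balls about the origin, to an $F$-helicoid.
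\end{corollary}

Theorem~\ref{main} depends on two structure theorems. The first concerns limits in which many sheets come together. Nothing is assumed about the surfaces away from those sheets.

\begin{theorem}\label{planes}
Suppose that $\S_n\in\cP$ contains the graphs of functions $u_{n,1}<\dots<u_{n,m(n)}$ on the unit disk, with gradients at most one, $m(n)\to\infty$ and $\max_j|u_{n,j}(0)|\to0$. Then along a subsequence these functions converge to one affine function, and every point of the corresponding plane is a limit of points of $\S_n$.
\end{theorem}

The second concerns multi-valued graphs. An {\em $\ve$-spiral over $[a,b]$} in $\S$ is a subset of $\S$ that, in some Euclidean coordinates, is the graph of a function $u(\rho,\theta)$ on $\{a\le\rho\le b,\ |\theta|\le10\pi\}$ with $|Du|\le\ve$, whose {\em separation} $w=u(\rho,\theta+2\pi)-u(\rho,\theta)$ never vanishes. It is {\em infinite} if $b=\infty$.

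\begin{theorem}\label{spirals}
There are $\ve_0,\Lambda,C>0$, depending only on $F$, such that:
\ben
\item Every $\frac{\ve_0}2$-spiral over $[a,\Lambda a]$ in $\S\in\cP$ extends to an infinite $\ve_0$-spiral in $\S$, on which $|Du-p|\le C(a/\rho)^{4/5}$ for a constant vector $p$.
\item Every non-flat $\S\in\cP$ contains such a spiral.
\een
\end{theorem}

For area, both structure theorems are consequences of~\cite{cm}. From~\cite{cm} we take several ideas: stable surfaces bounded by curves that run along two sheets, foliations by catenoids, and the sublinear growth of the separation. From~\cite{mr} we take the properness argument in Lemma~\ref{blowup} and the plan of the last step, which is to exclude horizontal tangent planes and then apply Picard's theorem. Our three-sheet lemma (Lemma~\ref{three}) is in the spirit of the arguments in~\cite{mr,mt} that bound the number of singular curves by topology, but it needs no curvature estimate. Two further ingredients replace the one-sided curvature estimate. One is a pair of stable surfaces, each of which shields the other from its boundary (Proposition~\ref{core}). The other is a flux identity that places all points of large curvature near one line (Claim~\ref{axis}).

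\section{Preliminaries.}

We use the following notation.
\begin{itemize}
\item $x=(x',x_3)$, and $(\rho,\theta)$ are polar coordinates for $x'$, with $\theta\in\R$.
\item $\B(p,r)$ is an open ball in $\rth$ and $B_\S(p,r)$ is an intrinsic ball.
\item $A$ is the second fundamental form and $K$ is the Gaussian curvature.
\item $Q^\eta$ is the open $\eta$-neighborhood of $Q\subset\rth$, and $\conv Q$ is its convex hull.
\end{itemize}

The following facts are standard.

\begin{enumerate}[(P1)]
\item The equation is $\tr(D^2F(N)A)=0$, so $|A|^2\le-CK$. A graph satisfies $\dv Df(Du)=0$ with $f(p)=F(-p,1)$. The difference of two solutions with bounded gradient solves a uniformly elliptic equation $\dv(aDw)=0$. Thus the Harnack inequality, unique continuation and the strong maximum principle hold, regardless of orientations since $F$ is even. The class $\cP$ is invariant under $x\mapsto\lambda x+b$. A linear change of coordinates replaces $F$ by another integrand with property (S).

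\item A compact $F$-minimal surface lies in the convex hull of its boundary. Hence, for $\S\in\cP$, the components of $\S$ in a convex open set are simply connected, and the part of $\S$ outside a compact convex set is connected. By Rad\'o's argument, a Jordan curve in $\S$ that is a graph over a circle bounds a graph in $\S$.

\item By (S) and the usual blow-up argument, a two-sided stable $F$-minimal surface satisfies $|A|\le C/d$, where $d$ is the intrinsic distance to its boundary. A disk that is the common smooth limit of two disjoint $F$-minimal normal graphs carries a positive Jacobi function, so it is stable.

\item Put $B=D^2F(N)$. Since $\tr(BA)=0$, we have $ABA=-\det(BA)B^{-1}$. So the Gauss map is weakly conformal from the metric $B^{-1}$ on $\S$ to the metric $D^2F$ on $\mathbb S^2$; compare~\cite{je}. We always give $\S$ this conformal structure, which is uniformly quasiconformal to the usual one. Then $g=\Psi\circ N$ is meromorphic for a fixed diffeomorphism $\Psi\colon\mathbb S^2\to\C\cup\{\infty\}$.

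\item For $\S\in\cP$, the area $a(R)$ of $B_\S(p,R)$ satisfies $a''(R)=2\pi+\int_{B_\S(p,R)}|K|$.
\end{enumerate}

\begin{lemma}\label{ftc}
A non-flat $\S\in\cP$ has infinite total curvature.
\end{lemma}
\begin{proof}
Suppose the total curvature is finite. By (P5) the area growth is quadratic, so $\S$ is conformally $\C$. The function $g$ has finite spherical area, so it is rational. Thus $N$ has a limit at infinity, say $e_3$, and $\S$ is a covering space over the exterior of a large horizontal disk. Each sheet adds a fixed amount to the area ratio, so the covering is finite. As $\S$ is embedded, its components there are graphs. By (P2), $\S$ is an entire graph. Then $g$ omits an open set, so it is constant.
\end{proof}

\begin{lemma}\label{blowup}
Let $D_n$ be embedded $F$-minimal disks, compact or in $\cP$. Let $x_n\in D_n$ and $s_n\le d_{D_n}(x_n,\partial D_n)$ satisfy $s_n|A|(x_n)\to\infty$. Then there are $y_n\in B_{D_n}(x_n,s_n)$ with $|A|(y_n)\ge|A|(x_n)$ such that a subsequence of $|A|(y_n)(D_n-y_n)$ converges smoothly, on intrinsic balls about the origin, to a non-flat $\S\in\cP$ of bounded curvature.
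\end{lemma}
\begin{proof}
Let $y_n$ maximize $|A|\,(s_n-d_{D_n}(x_n,\cdot))$. A disk with $K\le0$ has no geodesic loops or conjugate points. So the limit $\S$ is a complete, simply connected, non-flat immersed surface of bounded curvature. If two points of $\S$ had the same image, then $\S$ would be stable by (P3), hence flat. So $\S$ is embedded. In the same way, if a divergent sequence in $\S$ converges in $\rth$, then larger and larger intrinsic balls about its points subconverge to a plane.

Suppose that $\S$ is not proper. It cannot cross such a plane, so we may assume that $\inf_\S x_3=0$. Since the curvature is bounded, for small $\ve$ the surface is a graph of slope at most one and of uniform size near each point of $\{x_3\le\ve\}$. Let $V$ be a component of $\S\cap\{x_3<\ve\}$.

We claim that $V$ is a graph. Otherwise, take a path in $V$ from a point to a lower point on the same vertical line, and lift its closed projection again and again. Each lift lies below the previous one, and the initial points converge. So the lifts approach a limit plane, and eventually lie in graphs over a disk containing the projection. Such a lift is closed, a contradiction.

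Thus $V$ is the graph of a function $u$, equal to $\ve$ on the boundary of its domain. Then $\ve-u$, extended by zero, is a bounded subsolution on $\R^2$ of a uniformly elliptic equation in divergence form. Hence it is constant, which is impossible.
\end{proof}

The next lemma is the barrier construction of Meeks and Yau~\cite{my}.

\begin{lemma}\label{my}
Let $\S\in\cP$ and let $O$ be a bounded open set. Let $U$ be a union of components of $O-\S$ on the same side of $\S$, and let $S\subset\partial U$ be a union of components of $\S\cap O$. Then there is $E\subset U$ such that the mod $2$ sum $\G=\partial E+S$ is a smooth, two-sided, stable $F$-minimal surface, properly embedded in $O$. Each component of $\G$ is disjoint from $\S$ or is a component of $\S\cap O$.
\end{lemma}
\begin{proof}
Minimize the $F$-area in $O$ of $\partial E+S$ among sets $E\subset U$ of locally finite perimeter. In a small ball, $\G$ bounds a set that minimizes with one side of $\S$ as an obstacle. Since $\S$ is itself minimizing in small balls, the obstacle can be dropped. Hence $\G$ is smooth by~\cite{ass}. The last statement is the maximum principle. Components in $\S$ minimize to one side, and this implies stability because first eigenfunctions have a sign.
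\end{proof}

\section{The proof of Theorem~\ref{planes}.}

In this section $\S_n$ is any sequence in $\cP$. To avoid repeated subsequences we fix a free ultrafilter on $\mathbb N$. Limits are taken along it, and statements about $\S_n$ are meant to hold for a set of $n$ in it.

\begin{definition}
\ben
\item A {\em point over $z\in\rth$} is a sequence $p_n\in\S_n$ with limit $z$. A {\em lift} of a path is a sequence of paths in $\S_n$ converging uniformly to it.
\item Points or lifts are {\em joined along} a compact set $Q$ if, for every $\eta>0$, they lie in one component of $\S_n\cap Q^\eta$.
\item A smoothly convergent sequence of $F$-minimal graphs over a fixed domain is a {\em sheet} if the graphs lie in $\S_n$, and a {\em barrier} if they are disjoint from $\S_n$.
\item A {\em patch} is a disk that is the limit of a barrier and has a point over it.
\een
\end{definition}

A sheet, slightly shrunk and translated by a small enough amount, is a barrier.

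\begin{lemma}\label{lift}
A path in a patch can be lifted from any point over its initial point. Two patches with a common point coincide near it.
\end{lemma}
\begin{proof}
Let the patch $D$ be the limit of the barrier $D_n$, and let $\B$ be a small ball centered on $D$. Let $V_n$ be components of $\S_n\cap\B$ with a point over $p\in D\cap\frac12\B$, say lying above $D_n$. We claim that $V_n$ has a point over every $q\in D\cap\frac12\B$.

Otherwise $V_n$ misses a fixed ball about $q$. Take an annular domain in $D\cap\B$ that contains $p$ and has its inner boundary in that ball. For $0\le t\le t_0$, the implicit function theorem gives $F$-minimal graphs over it that agree with $D_n$ on the outer boundary and with $D_n+t$ on the inner one. Here $t_0$ does not depend on $n$. By the maximum principle, $V_n$ stays above them as $t$ increases. This keeps $V_n$ away from $p$, a contradiction.

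Chains of smaller and smaller balls now give the lifts. If two patches meet at $p$, the limit set of $V_n$ contains the first near $p$ and lies on one side of the second. So they coincide near $p$.
\end{proof}

Hence the patches fit together into disjoint, connected, injectively immersed $F$-minimal surfaces, which we call {\em leaves}.

\begin{lemma}\label{barrier}
Let $p_n,q_n$ be points over $z$.
\ben
\item If they are not joined along $\overline\B(z,s)$, then $z$ is the center of a patch of radius $cs$, where $c=c(F)>0$.
\item Let $L_0$ be an $F$-minimal graph that agrees with a patch near $z$. Let $Q\subset L_0$ be a contractible finite union of closed disks and arcs, with $z\in Q$. If the points are not joined along $Q$, then they are separated by a barrier over a neighborhood of $Q$ that converges to $L_0$.
\een
\end{lemma}
\begin{proof}
In item 1 let $O=\B(z,s)$. In item 2 let $O$ be a thin simply connected neighborhood of $Q$. In both cases $p_n$ and $q_n$ lie in different components of $\S_n\cap O$. The component $S$ of $p_n$ separates $O$. Apply Lemma~\ref{my} to the component $U$ of $O-\S_n$ adjacent to $S$ on the side of $q_n$.

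The resulting surface $\G$ bounds the union of $E$ and the other side of $S$. So it crosses an odd number of times a segment joining suitable points arbitrarily close to $p_n$ and $q_n$. By (P3), the pieces of $\G$ through this segment are graphs of definite size, which gives item 1.

In item 2 these pieces converge to $L_0$ near $z$, by Lemma~\ref{lift}. By (P3) and unique continuation they extend to graphs over a neighborhood of $Q$. One of them is crossed an odd number of times, and it does not contain both $p_n$ and $q_n$. After a tiny translation, if it lies in $\S_n$, it is the required barrier.
\end{proof}

\begin{lemma}[Three-sheet lemma]\label{three}
Let $Q_1,Q_2$ be disjoint compact sets. Let $\beta$ be a simple arc in a leaf $L$ from $Q_1$ to $Q_2$, otherwise disjoint from them, and put $Z=Q_1\cup\beta\cup Q_2$. Suppose that an arc in $L$ starts at an interior point of $\beta$, is otherwise disjoint from $Z$, and ends outside $\conv Z$. Take three lifts of $\beta$, no two of them joined along $\beta$. If their initial points are all joined along $Q_1$, then their end points are not all joined along $Q_2$.
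\end{lemma}
\begin{proof}
Suppose they are. For small $\eta$, let $V_i$ be the component of $\S_n\cap Q_i^\eta$ that joins them. Lift the extra arc from each of the three lifts. Let $V_3$ be the union of these new lifts, without short initial pieces, and of the part of $\S_n$ outside a small closed convex neighborhood of $\conv Z$. It is connected by (P2).

The sets $V_1,V_2,V_3$ are disjoint. The three lifts of $\beta$, with the short pieces attached, contain three disjoint tripods. Each has one foot on each $V_i$ and is otherwise disjoint from the $V_i$. So the plane $\S_n$ contains a graph with a $K_{3,3}$ minor, which is impossible.
\end{proof}

The extra arc will come from the following remark.
\begin{equation}\label{hull}
\text{If $Z\subset L\cup\{y_1,y_2\}$ is compact, then $L\not\subset\conv Z$.}
\end{equation}
Indeed, if $L\subset\conv Z$, then by the maximum principle no point of $L$ is an extreme point of $\conv Z$. So $\conv Z$ lies in the segment $[y_1,y_2]$, which is absurd.

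\begin{lemma}\label{complete}
Suppose there are three points over $z$, no two of them joined along $\{z\}$. Then the leaf $L$ through $z$ is complete outside one point.
\end{lemma}
\begin{proof}
Suppose that two divergent paths of finite length converge to $y_1\ne y_2$. From them we form a simple arc from $y_1$ to $y_2$ through $z$, whose interior is properly embedded in $L$. Write it as $Q_1\cup\beta\cup Q_2$, with $\beta$ a short arc about $z$. Lift $\beta$ through the three points.

Fix $s>0$ and continue the lifts along $Q_i$ to a point $x$ beyond which the remaining length is less than $cs/2$. There they are joined along $\overline\B(x,s)$. Otherwise Lemma~\ref{barrier} would give a patch containing the rest of the divergent path. As $s$ is arbitrary, the ends of the lifts of $\beta$ are joined along $Q_i$. The extra arc exists by~\eqref{hull}, and Lemma~\ref{three} is contradicted.
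\end{proof}

For the next three lemmas, $L_0$ is an $F$-minimal graph over an open disk or a plane. Each point of $L_0$, with at most one exception $y$, lies on a patch in $L_0$. Disks, circles and segments in $L_0$ are defined by projection. Arcs to be lifted are chosen to avoid $y$.

\begin{definition}
A {\em stack} around a closed disk $Q\subset L_0$ consists of a short radial segment $\beta$, from $\partial Q$ outward to a point $z$, and of lifts of $\beta$, called its {\em members}. No two members are joined along $\beta$, and all their initial points are joined along $Q$. The stack is {\em regular} if each member lies in a sheet.
\end{definition}

\begin{lemma}\label{stacks}
Let $m\in\mathbb N$ and $x\in L_0-\{y\}$.
\ben
\item Suppose that more than $2m^2$ points over $x$ are joined along the disk of radius $s$ about $x$, but no two of them along $\{x\}$. If $L_0$ contains the disk of radius $3s$ about $x$, then there is a stack with $m$ members around the disk of radius $2s$.
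\item Suppose that $|A|\to\infty$ at a point over $x$ that lies between two barriers. Then there are stacks with $m$ members around disks in any neighborhood of $x$, with all members between those barriers.
\een
\end{lemma}
\begin{proof}
Divide a segment of length $5s$ centered at $x$ as $Q_1\cup\beta\cup Q_2$, with $\beta$ short. Lift $\beta$ through the given points. By Lemma~\ref{three}, no three lifts have their ends joined along both $Q_1$ and $Q_2$. So for some $i$ there are $m$ lifts, no two of which have their ends joined along $Q_i$. Continuing these along $Q_i$ proves item 1.

For item 2 take $T_xL_0$ horizontal. The part $X_n$ of $\S_n$ between the barriers converges to $L_0$. So at a small scale $s$ about $x$, it lies in a slab as thin as we like relative to $s$. Blow up near the given point. By Lemmas~\ref{ftc} and~\ref{blowup} and the area formula, there is an open set of non-vertical directions, each of which is the normal at $2m^2$ or more points of the blow-up with $K\ne0$.

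Take a narrow horizontal band on a vertical circular cone or cylinder that has one of these directions as a normal. There is an $F$-minimal annulus with the same boundary, as $C^1$-close to the band as we like. To see this, rescale the band to unit width and use the implicit function theorem. Scale the annulus to radius $s$ and translate it so that its middle horizontal section passes through $x$ with one of the above normals. Its dilates by factors $\lambda\in[\frac13,2]$ about the center of that section foliate a shell in the thin slab, and each crosses the slab. Extend $\lambda$ inward by the value $\frac13$.

By the maximum principle, $\lambda$ has no local extremum on $X_n\cap\{\frac13<\lambda<2\}$. Together with (P2), this shows that the components of $X_n\cap\{\lambda\le t\}$ are simply connected for $\frac12\le t\le\frac32$. So the descending sectors at a saddle of $\lambda$ lie in different components below that level, and the components merge along a forest as $t$ increases.

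Near $x$ there are $2m^2$ nondegenerate saddles of $\lambda$, which lie in one component of $\{\lambda\le\frac32\}$. That component therefore contains more than $2m^2$ components of $\{\lambda<\frac12\}$. Each of these reaches $\{\lambda=\frac13\}$, so by Lemma~\ref{lift} each has a point over the point of $L_0$ on the axis. Now apply item 1.
\end{proof}

In the next two lemmas we are given a stack around $Q$, and $y$ lies in the interior of $Q$ if it exists.

\begin{lemma}\label{trapped}
Let $\tau\subset L_0$ be a simple arc that starts at $z$ and is otherwise disjoint from $Q\cup\beta$.
\ben
\item No three members have their end points joined along $\tau$.
\item Let $\G^-,\G^+$ be barriers over a neighborhood of $\tau$. Suppose that a member $\alpha^-$ ends below $\G^-$ and a member $\alpha^+$ ends above $\G^+$. Then the part of $\S_n$ above $\G^-$ and below $\G^+$ has bounded curvature near each point of $\tau-\{z\}$.
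\een
\end{lemma}
\begin{proof}
The set $Q\cup\beta\cup\tau$ does not separate $L_0$, so item 1 follows from Lemma~\ref{three}.

Suppose that item 2 fails at $x$. Lemma~\ref{stacks} gives a stack $(Q',\beta',z')$ near $x$ with three members, all between $\G^-$ and $\G^+$. Join $z'$ to $z$ by a simple arc $\tau'$ in the domain of $\G^\pm$, otherwise disjoint from $Q\cup\beta\cup Q'\cup\beta'$. By Lemma~\ref{three}, two members of the new stack have end points $p_n,q_n$ that are not joined along $\tau'\cup\beta\cup Q$. Let $\G$ be a barrier over this set with $p_n$ below it and $q_n$ above it.

The members $\alpha^\pm$ are joined along $Q\cup\beta$, so they are on the same side of $\G$, say above. Continue $\alpha^-$ along $\tau'$ to $z'$. It stays above $\G$ and below $\G^-$, whereas $p_n$ is below $\G$ and above $\G^-$. Lift two perpendicular segments through $z'$, one through each of these points. The projections of the two lifts meet. Over a common point we get $\G<\G^-<\G$, which is absurd. If $\alpha^\pm$ are below $\G$, use $\alpha^+$, $q_n$ and $\G^+$ instead.
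\end{proof}

\begin{lemma}\label{turns}
\ben
\item If the stack has eight members, there is a regular stack with six members around a slightly larger disk.
\item Suppose the stack is regular, with members $\alpha_1<\dots<\alpha_6$. Let $\Omega\subset L_0$ be a closed annulus concentric with $Q$ and outside $z$, and let $M>0$. Then $\alpha_3$ and $\alpha_4$ continue to graphs over $\Omega\cap\{|\theta|\le M\}$ with non-zero separation. The part of $\S_n$ between them consists of graphs over the same domain. All these graphs converge smoothly to $L_0$.
\een
\end{lemma}
\begin{proof}
For item 1, let $\tau$ be a very short radial extension of $\beta$. Any two members are separated by a barrier over $\tau$; draw an arrow from the lower one to the upper one. Every tournament has a directed path through all its vertices. Lemma~\ref{trapped} applies to the six inner members of this path, so their lifts along the second half of $\tau$ lie in sheets.

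For item 2, let $\tau$ be as in Lemma~\ref{trapped}. Over $\tau$ there is a barrier $\G^-$ separating two of $\alpha_1,\alpha_2,\alpha_3$ and a barrier $\G^+$ separating two of $\alpha_4,\alpha_5,\alpha_6$. So $\alpha_3$, $\alpha_4$ and everything between them continue as sheets along $\tau$. Each point $(\rho,\theta)$ of the domain is reached by an arc that first winds through the angle $\theta$ with slowly increasing radius and then runs radially. These arcs vary continuously, so the continuations fit together.

If the separation of one of these two graphs vanishes somewhere, it vanishes identically, because $\S_n$ is embedded. The resulting closed curve bounds a graph by (P2). That graph is a component of $\S_n$ in a solid cylinder containing $Q\cup\beta$. So it contains all six members, which is impossible.
\end{proof}

\begin{proposition}\label{core}
Suppose there are regular stacks with six members around disks that shrink to a point $y\in L_0$. If $L_0$ has an exceptional point, assume that it is $y$ and that it is interior to these disks. Then the leaf $L$ containing $L_0-\{y\}$ is a plane, possibly without the point $y$.
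\end{proposition}
\begin{proof}
If a divergent path of finite length converged to $y'\ne y$, we could join it to the end of $\beta$ for a small stack. The proof of Lemma~\ref{complete}, with $Q_1=Q$, would then give a contradiction. So $L$ is complete outside $y$. By (S), it suffices to show that each compact disk $\Delta$ in the universal cover of $L-\{y\}$ is stable. We may assume that its image contains a point $z_0\in L_0$ near $y$.

{\em Step 1: two stable surfaces.} Take a stack and two concentric circles just outside it, $c_1$ inside $c_2$, so small that the disk bounded by $c_2$ misses the image of $\Delta$. Let $I$ be the radial segment from $c_1$ to $z_0$. Apply Lemma~\ref{turns} to the stack, and then to the turns of the resulting graph. We obtain a graph $u$ in $\S_n$ with as many turns as we like, over an annulus containing $c_1\cup I$. Everything between its turns consists of sheets.

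Let $p_j$ be the $j$-th turn over $I$, numbered upward. Let $q_j^+$ and $q_j^-$ be the next sheets above and below it. Adjacent sheets have opposite normals, so $q_j^\pm$ are not turns of $u$. Let $W^\pm$ be the side of $\S_n$ that lies between $p_j$ and $q_j^\pm$. Over $c_1\cap I$, the sheets $p_j$ and $q_j^\pm$ are joined along the disk bounded by $c_1$. Otherwise a barrier over that disk would separate two consecutive turns of $u$.

By~\eqref{hull} there is a bounded convex open set $O$ that contains this disk, $c_2$, $I$ and the image of $\Delta$, with $L\not\subset\overline O$. Choose disjoint smooth simple arcs $\sigma^\pm\subset L-\{y\}$ that run from $c_2$ to the exterior of $\overline O$, avoiding $I$ and the inside of $c_2$. Fix a large $m$. Let $\gamma^\pm\subset\S_n$ consist of the turns $-m,\dots,m$ of $u$ over $c_2$, together with two {\em tails}. The tails are lifts of $\sigma^\pm$ from the two ends, stopped when they reach $\partial O$.

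The components of $\S_n\cap O$ are simply connected, so $\gamma^\pm$ bounds a subset $S^\pm$ of $\S_n\cap O$ mod 2. For $|j|<m-1$, go inward from $z_0$ along $p_j$, cross to $q_j^\pm$ near the disk bounded by $c_1$, and return along $q_j^\pm$. This path crosses $\gamma^\pm$ exactly once. The turns of $u$ are joined over $c_1$ without crossing $\gamma^\pm$. So we can choose $S^\pm$ to contain, over $z_0$, all these $p_j$ and none of the $q_j^\pm$.

Lemma~\ref{my}, applied in $O-\gamma^\pm$, gives stable surfaces $\G^\pm\subset\overline{W^\pm}$. Over $z_0$, the surface $\G^\pm$ meets the closed segment from $p_j$ to $q_j^\pm$. By (P3), it does so in a graph $G_j^\pm$ converging to $L$.

{\em Step 2: continuation over $\Delta$.} Consider the list $G_0^+<G_2^-<G_4^+<\cdots$. Its members lie alternately in $\G^+$ and $\G^-$. These two surfaces are embedded and do not cross each other. By the maximum principle, the members stay strictly ordered as long as they continue as graphs.

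Divide $\Delta$ into small cells, ordered starting from $z_0$ so that each meets the union of the previous ones in a connected set. We choose the cells so that around each there is a cylinder over a patch that misses $c_2$ and one of $\sigma^\pm$, and meets the other in at most one arc. The number of cells does not depend on $m$.

Suppose that an alternating list continues over the previous cells, and that the next cylinder misses $\sigma^-$. By (P3) and unique continuation, the members in $\G^-$ extend across a slightly smaller cylinder and divide it into slots. Since $\S_n$ does not cross $\G^-$, each tail of $\gamma^+$ meets at most two closed slots near the cell. A member of $\G^+$ in any other bounded slot is confined to that slot. So it is at a definite intrinsic distance from $\gamma^+$, and it extends over the cell. We discard the remaining members of $\G^+$, and enough neighbors to keep the list alternating. The number discarded is bounded by an absolute constant. The same holds with the signs exchanged.

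For $m$ large, some member continues over all of $\Delta$. So $\Delta$ is a smooth limit of stable disks.
\end{proof}

\begin{proposition}\label{flat}
If infinitely many distinct sheets pass over $z$, then the leaf $L$ through $z$ is a plane with at most one point removed.
\end{proposition}
\begin{proof}
By Lemma~\ref{complete}, $L$ is complete outside a point. We may assume that Proposition~\ref{core} applies at no point of $L$. Let $\Delta$ be a compact disk in the universal cover of $L$ whose image contains $z$. By Lemma~\ref{turns} and compactness, there is $s>0$ such that no disk of radius less than $s$ near this image has a stack with eight members around it. Divide $\Delta$ as before into cells much smaller than $s$.

Suppose that infinitely many sheets continue over the previous cells. Take a small disk that contains the next cell and is centered at a point of the previous ones. By item 1 of Lemma~\ref{stacks}, there is an infinite subfamily no two of whose sheets are joined along this disk. All but at most two of these lie between barriers over the disk. By item 2 of that lemma, they continue over the cell.

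Hence two disjoint sheets continue over $\Delta$, and $\Delta$ is stable by (P3). Now apply (S).
\end{proof}

Theorem~\ref{planes} follows from Proposition~\ref{flat} and Lemma~\ref{lift}.

\section{The proof of Theorem~\ref{spirals}.}

We first choose $\ve_0$. The separation $w$ of an $\ve_0$-spiral over $[1,R]$ has a sign, and it solves an equation whose coefficients are within $C\ve_0$ of constants. For constant coefficients, comparison with a homogeneous solution on a sector of angle $12\pi$ gives $|w(\kappa\rho,0)|\le C\kappa^{1/12}|w(\rho,0)|$ for $2\le\rho\le R/2\kappa$. Fix $\kappa$ large. By compactness, for small $\ve_0$ the same inequality holds with the factor $\kappa^{1/2}$. Hence
\begin{equation}\label{sub}
|w(\rho,0)|\le C\rho^{1/2}\qquad\text{for }2\le\rho\le R/2.
\end{equation}

\begin{claim}\label{step}
Given $M,\eta>0$, there is $\Lambda$ with the following property. Every $\ve_0$-spiral $u$ over $[1,R]$ with $R\ge\Lambda$ extends to $\{R/M\le\rho\le MR,\ |\theta|\le M\}$, with $|Du-Du(R,0)|\le\eta$ there. The part of $\S$ between consecutive turns consists of graphs with the same gradient bound.
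\end{claim}
\begin{proof}
Take counterexamples with $R_n\to\infty$ and $u_n(1,0)=0$, and scale them by $1/R_n$. By~\eqref{sub} and the Harnack inequality, the spirals converge to a single-valued Lipschitz solution on the punctured unit disk. It extends to a smooth graph $L_0$. The turns form regular stacks around all small disks centered at the origin. By Proposition~\ref{core} the leaf is a plane, and Lemma~\ref{turns}, applied on this plane, gives a contradiction.
\end{proof}

We now prove item 1, with $a=1$. Let $u$ be an $\ve_0$-spiral over $[1,R]$, $R\ge\Lambda$, with $|Du|\le\ve_0/2$ for $\rho\le\Lambda$. Put
$$\delta(\rho)=|w(\rho,0)|/\rho,\qquad \phi(\rho)=\rho\max_{|\theta|\le\pi}|D^2u(\rho,\theta)|.$$
We claim that for a fixed large $\kappa$, if $M$ is large and $\eta$ is small, then for $\Lambda\le\rho\le R$,
\begin{equation}\label{rec}
\delta(2\rho)\le2^{-4/5}\delta(\rho),\qquad
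\phi(\rho)\le\kappa^{-9/10}\max_{[\rho/\kappa,\kappa\rho]}\phi+C\delta(\rho).
\end{equation}
Both follow by compactness from Claim~\ref{step}, scaling so that $\rho=1$ and letting $M\to\infty$, $\eta\to0$. After a linear change of variables, the limiting equation is Laplace's.

For the first inequality, $w/w(1,0)$ converges to a positive harmonic function on the universal cover of the punctured plane, which is constant.

If the second fails with $C\to\infty$, subtract an affine function from $u$ and divide by $\max\phi$. The limit $v$ is a single-valued harmonic function with $\rho|D^2v|\le1$ on the annulus $\{1/\kappa<\rho<\kappa\}$. Its second complex derivative is holomorphic and has no residue. So its Laurent series gives $|D^2v|\le C/\kappa$ on the unit circle, with $C$ independent of $\kappa$. For $\kappa$ large this is a contradiction.

Claim~\ref{step} and interior estimates give $\phi,\delta\le C\eta$ on $[\Lambda/\kappa,\kappa R]$. Put $b(\rho)=(\Lambda/\rho)^{4/5}+(\rho/R)^{4/5}$. The first inequality in~\eqref{rec} gives $\delta\le C\eta b$. Let $\mu$ be the maximum of $\phi/b$ on $[\Lambda/\kappa,\kappa R]$. If it is attained in $[\Lambda,R]$, then $\mu\le\kappa^{-1/10}\mu+C\eta$. If not, it is attained where $b\ge1$. In both cases
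$$\phi\le C\eta\,b.$$
Integrating, $|Du(\rho,0)-Du(\Lambda,0)|\le C\eta$ on $[\Lambda,R]$. For small $\eta$, Claim~\ref{step} then extends $u$ to an $\ve_0$-spiral over $[1,2R]$. So $u$ extends to infinity. Letting $R\to\infty$ gives $\phi,\delta\le C\rho^{-4/5}$, and the Harnack inequality for $w$ transfers the bound on $\phi$ to the other turns. This proves item 1.

By Lemma~\ref{blowup}, item 2 follows from the next claim.

\begin{claim}
Let $\S\in\cP$ be non-flat with $|A|\le1$. Then, for all $\ve$ and $\Lambda$, it contains an $\ve$-spiral over some interval $[a,\Lambda a]$.
\end{claim}
\begin{proof}
Call $B_\S(x,r)$ {\em graphical} if $|A|\le1/r$ on it. Suppose first that, for some $\epsilon>0$, there is no bound on the number of disjoint graphical balls of radius $\epsilon R$ in intrinsic balls of radius $R$. After scaling and translating, the pigeonhole principle gives infinitely many sheets over one point, all joined along a fixed ball. Their leaf is planar by Proposition~\ref{flat}. By Lemma~\ref{barrier} they are joined along a large disk in that plane. Lemmas~\ref{stacks} and~\ref{turns} now give the spiral.

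So we assume that
\begin{equation}\label{few}
\text{for each $\epsilon>0$ this number is bounded,}
\end{equation}
and we show that $\S$ has quadratic area growth. By (P5) this contradicts Lemma~\ref{ftc}.

Let $r(x)\ge1$ be the radius of the largest graphical ball about $x$. It is a 1-Lipschitz function. Call $x$ {\em critical of scale $t$} if $|A|(x)=1/t$ and $|A|\le2/t$ on $B_\S(x,t)$. By moving repeatedly to points of twice the curvature, we find within distance $3r(x)$ of any $x$ a critical point of scale at most $r(x)$. For each $j\ge0$ choose a maximal $2^j$-separated set of critical points with scale in $[2^j,2^{j+1})$. Let $n(R)$ be the number of chosen points in $B_\S(x_0,R)$, for a fixed $x_0$ and large $R$. Their scales are at most $CR$.

By Proposition~\ref{flat}, an extrinsic ball of radius $2^j$ contains a bounded number of the points chosen for $j$. Hence $n(R)\le CR^3$. Each such point is the center of a disk of radius $c2^j$ on which $|A|$ is comparable to $2^{-j}$, and these disks have bounded overlap. So (P5) gives $n(R)\le Ca(CR)/R^2$.

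By~\eqref{few}, the points with $2^i\le r<2^{i+1}$ within distance $C2^i$ of a given point have area at most $C4^i$. Also by~\eqref{few}, the points of $B_\S(x_0,R)$ with $r\ge\epsilon R$ have area at most $C_\epsilon R^2$. Summing over $2^i\le\epsilon R$,
$$a(R)\le C\epsilon^2R^2\,n(CR)+C_\epsilon R^2.$$
So $\Theta(R)=a(R)/R^2$ satisfies $\Theta(R)\le CR^3$ and $\Theta(R)\le C\epsilon^2\Theta(CR)+C_\epsilon$, with $C$ independent of $\epsilon$. For small $\epsilon$, iteration shows that $\Theta$ is bounded.
\end{proof}

This completes the proof of Theorem~\ref{spirals}.

\section{The proof of Theorem~\ref{main}.}\label{sec5}

Let $\S\in\cP$ be non-flat. By Theorem~\ref{spirals} it contains an infinite spiral. Two such spirals with different limit planes would cross, so all have the same limit plane, which we take to be horizontal. After a linear change of coordinates that preserves horizontal planes, and multiplication of $F$ by a constant, we may assume that
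\begin{equation}\label{norm}
F(e_3)=1,\qquad DF(e_3)=e_3,\qquad D^2F(e_3)=\mathrm{Id}\ \text{ on }e_3^\perp.
\end{equation}
We choose $\Psi$ with $\Psi(e_3)=0$ and $\Psi(-e_3)=\infty$.

\begin{claim}\label{ends}
After possibly reversing $\theta$, there are graphs $u_1<\dots<u_k<u_1(\cdot,\theta+2\pi)$ in $\S$, with no other points of $\S$ between them, such that:
\ben
\item On each bounded range of $\theta$, they are defined for large $\rho$ and $Du_i=O(\rho^{-4/5})$.
\item Every infinite spiral in $\S$ lies, for large $\rho$, in one of them over a bounded range of $\theta$.
\een
\end{claim}
\begin{proof}
Let $u_1$ continue an infinite spiral. Claim~\ref{step} gives the graphs $u_i$. Their number is finite because $\S$ is proper. Item 1 follows from Theorem~\ref{spirals}.

Suppose that another infinite spiral has no turn between two turns of $u_1$. Then, say, three of its turns lie above every turn of $u_1$. Scale $\S$ down. These three turns and three turns of $u_1$ form regular stacks on the horizontal plane, because they are connected through a fixed compact set. By Lemma~\ref{turns}, for large $\rho$ the part of $\S$ between the two triples consists of graphs. Their number is finite and independent of $\rho$. But for large $\rho$ they include arbitrarily many turns of $u_1$, a contradiction.
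\end{proof}

Adjacent graphs have opposite normals, so $k$ is even.

Let $X$ be the position vector of $\S$. The flux form $DF(N)\times dX$ is closed, by the equation. Let $X^*=(x^{*\prime},x_3^*)$ be a primitive. Let $J=e_3\times\cdot\,$ and put $Y^\pm=x'\pm Jx^{*\prime}$. On a graph with normal near $\pm e_3$, \eqref{norm} gives $DF(N)=\pm(-Du,1)+O(|Du|^2)$. Hence
\begin{equation}\label{flux}
|dY^\pm|\le C|N\mp e_3|^2,\qquad x'=\tfrac12(Y^++Y^-).
\end{equation}

\begin{claim}\label{axis}
There is $C$ such that $|x'|\le C+C/|A|(x)$ on $\S$.
\end{claim}
\begin{proof}
Suppose that $u_i$ has normal near $\pm e_3$. Then $|dY^\pm|=O(\rho^{-8/5})$ on bounded ranges of $\theta$. So $Y^\pm$ has a limit $c_i$ as $\rho\to\infty$, and the limit does not depend on $\theta$.

If the claim fails, there are $x_n\in\S$ with $|x_n'|\to\infty$ and $|x_n'|/r_n\to\infty$, where $r_n=1/|A|(x_n)$. By Lemma~\ref{blowup} we may assume that $(\S-x_n)/r_n$ converges to a non-flat $\S'\in\cP$. As in Claim~\ref{ends}, $\S'$ contains two infinite spirals with opposite normals. So $\S$ contains two $\frac{\ve_0}2$-spirals with opposite normals over $[ar_n,\Lambda ar_n]$, within intrinsic distance $Cr_n$ of $x_n$. Here $a$ and $C$ do not depend on $n$.

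By Theorem~\ref{spirals} they extend to infinity, with $|N\mp e_3|\le C(r_n/\rho)^{4/5}$. Integrate~\eqref{flux} along them and use item 2 of Claim~\ref{ends}. Each of $Y^\pm(x_n)$ is then within $Cr_n$ of one of $c_1,\dots,c_k$. So $|x_n'|\le C+Cr_n$, a contradiction.
\end{proof}

We next describe $\S$ near the horizontal plane, in the coordinates $\xi=(s,\theta)$, $s=\log\rho$. Take points of $\S$ with $\rho\to\infty$ and $x_3/\rho\to0$, and scale by $1/\rho$. The curvature is bounded away from the vertical axis, by Claim~\ref{axis}, and the surface does not cross $u_1$. So the sheets through these points converge to the horizontal plane, on compact subsets of the $\xi$-plane. If their separations are not zero, then after normalization they converge to a positive harmonic function of $\xi$, which is constant.

Thus, given a small $\ve\le\frac1{100}$, there are $\eta,R_0>0$ such that on $\{\rho\ge R_0,\ |x_3|\le3\eta\rho\}$ the surface has slope at most $\ve$, and the separations satisfy
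\begin{equation}\label{harnack}
|\nabla_\xi\log w|\le\ve.
\end{equation}
The left side tends to zero when $\rho\to\infty$ and $x_3/\rho\to0$. For $0\le\theta\le2\pi$ we have
\begin{equation}\label{sum}
u_i(s,\theta+2\pi j)=u_i(s,\theta)+\sum_{l=0}^{j-1}w_i(s,\theta+2\pi l),\qquad |u_i(s,\theta)|+w_i(s,\theta)\le Ce^{s/5},
\end{equation}
and similarly for $j<0$. So along one turn the height varies by a factor of at most $e^{2\pi\ve}$, up to an error $O(e^{s/5})$. By properness, each $u_i$ continues along every large circle until it reaches the heights $\pm2\eta\rho$. Increasing $R_0$, every point of $\S$ in
$$\mathcal R=\{\rho\ge R_0,\ |x_3|\le\eta\rho\}$$
lies between two turns of $u_1$. Following the circle back to $\theta=0$, we see that it lies on one of the $u_i$. By~\eqref{harnack} and~\eqref{sum},
\begin{equation}\label{growth}
|u_i(\xi)|\le Ce^{|\xi|/4}\quad\text{in }\mathcal R.
\end{equation}

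\begin{claim}\label{levels}
The function $x_3$ has no critical points on $\S$, each of its level sets is a single proper arc, and $k=2$.
\end{claim}
\begin{proof}
We show that $\{x_3>t\}$ is connected for each $t$.

{\em Step 1: a limit plane at positive height.} Put $H_j(s)=u_1(s,2\pi j)-u_1(s,0)$, and let $j(s)$ be the first $j$ with $H_j(s)\ge\eta e^s/2$. By~\eqref{harnack}, $|\partial_s\log H_j|\le\ve$ from then on, and these turns stay in $\mathcal R$.

We claim that $j(s+1)-j(s)$ is unbounded. Otherwise $j(s)\le Cs$. At radius $e^{2s}$ the first $j(s)$ turns have height $o(e^{2s})$, so there the left side of~\eqref{harnack} is $o(1)$. Hence $H_{j(s)}(2s)\le e^{2s/5+o(s)}$. This gives $H_{j(s)}(s)\le e^{(2/5+\ve+o(1))s}$, which is false.

So there are radii $\rho_n\to\infty$ at which more and more turns have height between $\eta\rho_n/10$ and $2\eta\rho_n/3$. Apply Proposition~\ref{flat} to $\S_n=\S/\rho_n$. Infinitely many of these turns pass over one point of a leaf whose closure is a plane $P$. This plane cannot cross $\{x_3=0\}$, so $P=\{x_3=b\}$ with $\eta/10\le b\le2\eta/3$.

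{\em Step 2: only one component is high.} For large $\rho$, the part of $u_i$ in the band $\{\eta\rho/20\le x_3\le\eta\rho\}$ lies in a single component $T_i$ of $\{x_3>t\}$. By Lemma~\ref{lift}, $T_1$ has a point over every point of $P$.

No other component has a point over $P$. If one did, item 1 of Lemma~\ref{barrier} would give a patch there. This patch cannot cross the leaf, so it lies in $P$. Item 2 of that lemma would then give barriers over arbitrarily large disks in $P$. But along the unit circle $u_1$ climbs from height $o(1)$ to $2\eta$, so it would cross them.

The turns of each $u_i$ lie between those of $u_1$, so $T_i=T_1$. Let $T$ be any other component. Outside a compact set it misses the band. It cannot go to infinity in the cone above the band, since it would then have a point over $P$. So outside a compact set, $T$ lies in $\mathcal R$ below the band.

{\em Step 3: there is no low component.} On the $\xi$-plane of $u_i$, for large $s$, let $v=u_i-t$ on $T$ and $v=0$ elsewhere. Each $\theta$-interval of length $2\pi$ contains a zero of $v$. Otherwise all later turns would lie in $T$, and $T$ would reach the band. So for any weight $\psi$,
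$$\int|\nabla(\psi v)|^2\ge\frac14\int\psi^2v^2.$$
On $\{v>0\}$ we have $\dv(a\nabla v)=0$, with $a$ symmetric and $0.9\le a\le1.1$ if $\ve$ is small. Hence
$$\int\langle a\nabla(\psi v),\nabla(\psi v)\rangle=\int v^2\langle a\nabla\psi,\nabla\psi\rangle.$$
Take $\psi=\chi(s)\min(e^{|\xi|/3},Me^{-|\xi|/3})$, where $\chi$ cuts off the small values of $s$. This is allowed by~\eqref{growth}. Since $0.9/4>1.1/9$, the integral $\int\psi^2v^2$ is bounded independently of $M$. So $v$ is square integrable at infinity, and since it is a subsolution, $v\to0$. Thus $x_3$ has an interior maximum on $T$, a contradiction.

So $\{x_3>t\}$ is connected, and by symmetry so is $\{x_3<t\}$. A critical point of $x_3$ would be a saddle, and by the Jordan curve theorem it would disconnect one of these sets. Level sets contain no closed curves, so each is a single proper arc. Every $u_i$ contains an end of this arc, so $k=2$.
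\end{proof}

On $N^\perp$, the forms $dx_3$ and $dx_3^*$ are the products with $e_3$ and $e_3\times DF(N)$. Both have norm at most $C|N'|$. By convexity and~\eqref{norm},
\begin{equation}\label{det}
|\det(e_3,e_3\times DF(N),N)|=\langle DF(N)',N'\rangle\ge F(N)-|N_3|\ge c|N'|^2.
\end{equation}
So, for a fixed choice of sign, $h=x_3\pm ix_3^*$ solves a uniformly elliptic $\R$-linear Beltrami equation
\begin{equation}\label{belt}
dx_3^*=a_1(N)\,dx_3+a_2(N)\,{*dx_3},
\end{equation}
whose coefficients depend only on $N$. By Claim~\ref{levels}, $h$ is injective.

\begin{claim}
$\S$ is conformally $\C$, and $h$ is a quasiconformal homeomorphism onto $\C$.
\end{claim}
\begin{proof}
Outside a compact set, $\S\cap\{|x_3|\le t\}$ lies in the two $\xi$-planes. Logarithmic cutoffs in $|\xi|$ give compactly supported functions on it that tend to $1$ and whose Dirichlet integrals tend to $0$. Transplant them by $h$ to the strip $\{|\re h|\le t\}$ and extend them by zero. If the simply connected domain $h(\S)$ were not $\C$, then for some $t$ they would all vanish on a fixed nondegenerate continuum in the strip. Such a set has positive capacity, so this is impossible.
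\end{proof}

\begin{claim}\label{gauss}
There is a global conformal coordinate $\zeta$ in which $g=e^\zeta$.
\end{claim}
\begin{proof}
Let $\zeta$ be any global conformal coordinate. By Claim~\ref{levels}, $g=e^f$ with $f$ entire. We show that $\{\re f<0\}$ is connected. One of its components contains all points of $\S\cap\mathcal R$ with upward normal. Let $V$ be another component. A quasiconformal map of $\C$ has polynomial growth, so on $V$,
$$|X|\le C(1+|x_3|)\le C(1+|\zeta|)^C.$$
Let $v=-\re f$ on $V$ and $v=0$ elsewhere. It is subharmonic, and the components of its zero set are unbounded.

Suppose that $v(\zeta_0)$ is large. Let $\zeta_1$ maximize $(1-|\zeta-\zeta_0|)v$, and put $M=v(\zeta_1)\ge v(\zeta_0)$. Then $v\le2M$ on the disk of radius $1/M$ about $\zeta_1$. By Beurling's estimate for harmonic measure, $V$ contains the concentric disk of radius $c/M$. By the Harnack inequality, $|N-e_3|\le Ce^{-cM}$ on half of it.

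There $x'$ is quasiregular, with uniformly bounded dilatation. So on the disk $D$ of radius $c/4M$, the Caccioppoli inequality gives
$$\mathrm{Area}\,h(D)\le Ce^{-2cM}\int_D|\nabla x'|^2\le Ce^{-2cM}(1+|\zeta_0|)^C.$$
On the other hand, quasisymmetry gives $\mathrm{Area}\,h(D)\ge cM^{-C}(1+|\zeta_0|)^{-C}$. Hence $v\le C\log(2+|\zeta|)$. Beurling's estimate on large disks now gives $v=0$, a contradiction.

In the same way $\{\re f>0\}$ is connected. So $\{\re f=0\}$ is a single regular curve, and $f$ is injective on it. By Picard's theorem $f$ is a polynomial, and its degree is one.
\end{proof}

In this coordinate, \eqref{belt} is an equation on $\C$ that depends only on $F$ and has period $2\pi i$. We use the following theorem~\cite[Section 6.2]{aim}: {\em a uniformly elliptic $\R$-linear Beltrami equation on $\C$ has exactly one homeomorphic solution with given distinct values at two given points.}

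\begin{claim}\label{period}
Every homeomorphic solution $\varphi$ of~\eqref{belt} satisfies $\varphi(\zeta+2\pi i)=\varphi(\zeta)+\mathrm{const}$.
\end{claim}
\begin{proof}
By the theorem, the difference of two homeomorphic solutions is injective or constant. So those with $\varphi(0)=0$, together with $0$, form a real vector space, and $e(\varphi)=\varphi(2\pi i)$ identifies it with $\C$. The linear map $T\varphi=\varphi(\cdot+2\pi i)-e(\varphi)$ acts on this space, and
$$\varphi(2\pi i(n+1))-\varphi(2\pi in)=e(T^n\varphi)\qquad(n\in\mathbb Z).$$
Since $\varphi$ grows polynomially, the eigenvalues of $T$ have modulus one. If one of them were not $1$, then $\varphi(2\pi in)$ would be bounded for some $\varphi\ne0$, which is impossible. So $T$ is unipotent. If $T\varphi\ne\varphi$, then $|\varphi(2\pi in)|$ grows like $n^2$ while $\varphi(2\pi in)-\varphi(-2\pi in)=O(n)$. This contradicts quasisymmetry.
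\end{proof}

The conformal map $dX$ into $N^\perp$ is determined linearly by $dx_3$. So $X$ and $X^*$ change by constant vectors $p$ and $p^*$ under $\zeta\mapsto\zeta+2\pi i$, and $p\ne0$ because $\S$ is embedded. Together with Claim~\ref{gauss}, this proves item 1 of the theorem.

The translation by $p$ preserves $N$ and takes infinite spirals to infinite spirals. So it preserves each of $u_1,u_2$, and with them the limits $c_1,c_2$ of $Y^\pm$. Hence $Y^\pm$ have no periods. By~\eqref{flux}, $p$ is parallel to $e_3=DF(e_3)$.

This translation shifts both $u_1$ and $u_2$ by the same number $m$ of turns. Along a circle, $dx_3^*=\mp\,\partial_su\,d\theta+O(\rho^{-3/5})\,d\theta$ on a graph with normal near $\pm e_3$. So
$$\partial_s\int_0^{2\pi m}(u_2-u_1)\,d\theta\longrightarrow\pm2p_3^*\qquad(s\to\infty).$$
Since $0<u_2-u_1<|p|$, we get $p_3^*=0$.

Thus, if we normalize $h(0)=0$, then $e(h)$ is real. This determines $h$ up to a real factor, and so it determines $X$ up to $x\mapsto\lambda x+b$. Existence is Proposition~\ref{exist} below. This completes the proof of Theorem~\ref{main}.

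\section{Appendix.}

Here $F$ is an arbitrary integrand. We first recall the result of~\cite{dhw} quoted in the Introduction.

\begin{proposition}
If the ellipticity ratio of $F$ is less than $8$, then $F$ has property {\rm(S)}.
\end{proposition}
\begin{proof}
Let $m$ and $M$ be the extreme eigenvalues, and take $y=0$. Multiply the induced metric by $|x|^{-2}$. The new metric is complete; let $\tilde K$ be its curvature.

At a point, let $t\ge1$ be the ratio of the eigenvalues of $B=D^2F(N)$. The equation gives $(\tr A)^2\le(t-1)^2|K|/t$. On any surface $\Delta\log|x|\ge-(\tr A)^2/8$. Hence
$$|x|^{-2}\tilde K=K+\Delta\log|x|\ge\tfrac{1+t}2K\ge\tfrac{\tr B}{2m}K.$$
The stability inequality is $\int\langle B\nabla\psi,\nabla\psi\rangle+K\tr B\,\psi^2\ge0$. So $-\tilde\Delta+\frac{2m}M\tilde K\ge0$, with $\frac{2m}M>\frac14$. By Castillon's theorem~\cite{ca}, a complete non-compact surface with this property is conformally $\C$ or $\C-\{0\}$. Logarithmic cutoffs in the stability inequality then give $K=0$.
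\end{proof}

\begin{proposition}\label{exist}
For each unit vector $\nu$ there is an $F$-helicoid with limit normal $\nu$.
\end{proposition}
\begin{proof}
Assume $\nu=e_3$ and~\eqref{norm}, and put $N=\Psi^{-1}(e^\zeta)$. By Claim~\ref{period}, whose proof does not use (S), equation~\eqref{belt} has a homeomorphic solution with $h(\zeta+2\pi i)=h(\zeta)+1$. The coefficients are smooth, so $dh$ never vanishes. Let $\omega$ be the positively oriented conformal 1-form with values in $(N^\perp,B^{-1})$ whose third component is $d\re h$.

The map $B\,dN\circ\omega^{-1}$ is anticonformal, so it is traceless and $dN\circ\omega^{-1}$ is symmetric. Now differentiate $\langle N,\omega\rangle=0$, $\langle e_3,\omega\rangle=dx_3$ and $\langle e_3\times DF(N),\omega\rangle=dx_3^*$. We find that $d\omega$ is orthogonal to the three vectors in~\eqref{det}. So $\omega=dX$ for an $F$-minimal immersion $X$ with Gauss map $N$.

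By~\eqref{norm}, equation~\eqref{belt} differs from the Cauchy--Riemann equation by $O(e^{-|\re\zeta|})$. The Teichm\"uller--Wittich--Belinskii theorem~\cite[V.6]{lv} shows that $h-\zeta/2\pi i$ has a limit at each end of the cylinder $\C/2\pi i\mathbb Z$. By interior estimates, $dh\to d\zeta/2\pi i$. So at each end, up to conjugation, $dx'=(c+o(1))e^{\pm\zeta}d\zeta$ with $c\ne0$ and with the exponential growing. By~\eqref{flux}, $Y^\pm$ have no periods. So $X$ induces a proper immersion of the cylinder into $\rth/\mathbb Ze_3$, and each end is a graph over the exterior of a disk.

Since $F$ is even, the antipodal map lifts to an anticonformal map $\sigma$ of $\C$ with $\sigma^2(\zeta)=\zeta+2\pi i$. The immersion $X\circ\sigma$ has the normal $N$, and its function $h$ has period $1$. By uniqueness, $X\circ\sigma=X+\frac12e_3$. So the two ends are disjoint.

Finally, deform $F$ linearly to the area integrand, for which $X$ is the helicoid. The immersions vary continuously, and the description of the ends is uniform. So embeddedness is an open condition. It is also closed: by the maximum principle a limit of embeddings is a covering of its image, and it is injective at the ends.
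\end{proof}

\end{document}
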